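\documentclass{amsart}

\usepackage{a4wide}
\usepackage{amssymb}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\theta}{\vartheta}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\C}{{\mathbb{C}}}
\DeclareMathOperator{\Sk}{Sk}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\theoremstyle{definition}
\newtheorem{defi}{Definition}

\begin{document}

\title[Liouville domains]{Liouville domains with handles of high index and hypersurfaces of contact type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that a compact domain in an exact symplectic manifold of dimension $2n\ge 8$ is isotopic to a Liouville domain if it has a handle decomposition without handles of index larger than $2n-3$.
  In particular, every closed simply connected hypersurface in $\R^{2n}$ is isotopic to one of contact type, and Eliashberg's existence theorem for Stein domains holds for Liouville domains with the bound $n$ replaced by $2n-3$.
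  The resulting Liouville manifolds are classified by their almost complex structures.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Giroux's open book construction \cite{Giroux} builds a closed contact manifold from a symplectomorphism of a Liouville domain, that is, of a compact exact symplectic manifold with convex boundary.
In the standard examples this domain is Stein.
For instance, the open books that van Koert and Niederkr\"uger \cite{vKN} found on Brieskorn manifolds have the cotangent bundle of a sphere as their page.
The topology of Stein domains is understood: by Eliashberg \cite{Eli90}, a compact almost complex manifold of dimension $2n\ge6$ is a Stein domain if and only if it has a handle decomposition with handles of index at most $n$.
But open books and fillings only require convexity, and this leads to two questions.
Which manifolds are Liouville domains?
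Which hypersurfaces of a given symplectic manifold are of contact type, up to isotopy?

Liouville domains with handles of index larger than $n$ were discovered by McDuff \cite{McDuff}.
Further examples are due to Geiges \cite{Geiges}, Mitsumatsu \cite{Mitsumatsu}, Massot, Niederkr\"uger and Wendl \cite{MNW}, and Huang \cite{Huang}, and more can be derived from these by taking products and Donaldson divisors \cite{ACS}.
None of these constructions starts from a prescribed manifold; see \cite[Section~1.2]{BCHH} for the state of the subject.
Eliashberg and Murphy \cite{EM23} did construct Liouville \emph{cobordisms} of arbitrary topology, but their concave boundary is overtwisted and so cannot be filled.
For the second question, the known general results again concern handles of index at most $n$ \cite{EM13,CE15}.
In $\R^4$ there are subtle obstructions: Mark and Tosun \cite{MT} showed that no Brieskorn homology sphere is a hypersurface of contact type.

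We answer both questions for all manifolds that can be built without handles of index $2n-2$ and $2n-1$.
For a compact connected manifold $W$ with boundary, of dimension $2n\ge 6$, this condition is equivalent to the pair $(W,\partial W)$ being $2$-connected \cite{Wall}.

\begin{theorem}\label{ambient}
  Let $(M,d\lambda)$ be an exact symplectic manifold of dimension $2n\ge 8$.
  Let $W\subset M$ be a compact connected domain with smooth boundary such that $(W,\partial W)$ is $2$-connected.
  Then there are a domain $W'$ ambiently isotopic to $W$ and a compactly supported function $H$ such that $(W',\lambda+dH)$ is a Liouville domain.
\end{theorem}

\begin{coro}\label{hypersurface}
  Every closed simply connected hypersurface in $\R^{2n}$, $2n\ge 8$, is isotopic to a hypersurface of restricted contact type.
\end{coro}

In dimension $6$ we have $2n-3=n$, and the corollary follows there from the embedding theorem for flexible Weinstein domains \cite{EM13}.

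The domains in Theorem~\ref{ambient} are of a special kind that we call \emph{thin} (Definition~\ref{thin}).
Thin domains satisfy an $h$-principle for both existence and uniqueness.

\begin{theorem}\label{classification}
  Let $W$ be a compact connected manifold with boundary, of dimension $2n\ge 8$, such that $(W,\partial W)$ is $2$-connected.
  \begin{enumerate}
  \item Every non-degenerate $2$-form on $W$ is homotopic through non-degenerate forms to $d\lambda$, where $(W,\lambda)$ is a thin Liouville domain.
  \item If $(W,\lambda_0)$ and $(W,\lambda_1)$ are thin, and $d\lambda_0$ is homotopic to $d\lambda_1$ through non-degenerate forms, then their completions are exact symplectomorphic.
  \end{enumerate}
\end{theorem}

For example, every closed $2$-connected almost complex manifold of dimension at least $8$ becomes a Liouville domain when a ball is removed.
The product $V\times D^2$ is a Liouville domain for \emph{every} compact connected almost complex manifold $V$ with non-empty boundary and $\dim V\ge6$.
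All these manifolds can serve as pages of contact open books.
There is also a version for cobordisms.
In contrast to \cite{EM23}, the concave boundary is arbitrary, while the convex boundary is not prescribed.

\begin{theorem}\label{cobordism}
  Let $W$ be a compact connected cobordism of dimension $2n\ge 8$ such that $(W,\partial_+W)$ is $2$-connected.
  Let $\eta$ be a non-degenerate $2$-form on $W$ that agrees near $\partial_-W$ with the symplectization of a contact form on $\partial_-W$.
  Then $\eta$ is homotopic, relative to $\partial_-W$, to $d\lambda$ for a Liouville cobordism $(W,\lambda)$.
\end{theorem}

The bound $n$ for Stein domains comes from the fact that the core of a Weinstein handle is isotropic.
We replace the core by a \emph{symplectic} submanifold $C$ of codimension two that collapses onto it.
This submanifold is attached along a contact submanifold of codimension two, which can be chosen overtwisted even though the ambient contact manifold is fillable.
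The theorem of Eliashberg and Murphy then turns $C$ into a Liouville cobordism, whatever its topology.
A thin product $C\times D^2$ serves as the handle, and the new part of the boundary is an open book with page $C$ and trivial monodromy.

Products of a symplectic manifold with a disk have been used as handles before, notably to cap off open books \cite{Eli04,DGZ}.
The corrugation in Section~\ref{codim two} is Gromov's \cite{Gromov}.
The uniqueness proof uses the Mazur-type argument of Eliashberg and Gromov \cite{EG}, which Eliashberg, Ogawa and Yoshiyasu \cite{EOY} combined with embeddings in codimension two to study products $V\times\C$.

Handles of index $2n-1$ cannot be allowed in Theorem~\ref{ambient}.
Indeed, if a spherical shell in $\R^{2n}$ were isotopic to a Liouville domain, then Stokes' theorem would give its hole negative volume.
We do not decide whether index $2n-2$ can be allowed in Theorem~\ref{ambient}, nor do we treat the two highest indices in the abstract existence problem.

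\section{Notation \& Definitions}\label{notation}

\subsection{Liouville cobordisms}

A cobordism is a compact manifold $W$ with $\partial W=\partial_-W\sqcup\partial_+W$.
We write $D^2_\delta\subset\C$ for the disk of radius $\delta$, and $\lambda_{\C}=\frac12r^2\,d\theta$.

\begin{defi}
  Let $\lambda$ be a $1$-form such that $d\lambda$ is symplectic.
  Its \textbf{Liouville field} $Z$ is given by $i_Zd\lambda=\lambda$, and the flow of $Z$ is denoted by $Z^T$.
  A cobordism $(W,\lambda)$ is a \textbf{Liouville cobordism} if $Z$ points inward along $\partial_-W$ and outward along $\partial_+W$.
  It is a \textbf{Liouville domain} if $\partial_-W=\emptyset$.
\end{defi}

By Stokes' theorem, every component of a Liouville cobordism meets $\partial_+W$.
The \textbf{completion} of a Liouville domain is obtained by attaching the positive half of the symplectization of its boundary, and its \textbf{skeleton} is $\Sk(W)=\bigcap_{T>0}Z^{-T}(W)$.
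A closed hypersurface in $\R^{2n}$ is of \textbf{restricted contact type} if it is transverse to the Liouville field of a global primitive of the standard symplectic form.

\begin{defi}
  Let $(V,d\lambda_V)$ and $(M,d\lambda)$ be exact symplectic manifolds with $V$ compact.
  An \textbf{exact embedding} is an embedding $f\colon V\to M$ together with a function $F$ such that $f^*\lambda=\lambda_V+dF$.
  A \textbf{formal embedding} is an embedding $f$ together with a homotopy of injective bundle maps $\Phi_u\colon TV\to TM$, $u\in[0,1]$, covering $f$, such that $\Phi_0=df$ and $\Phi_1^*d\lambda=d\lambda_V$.
\end{defi}

An exact embedding is regarded as a formal one with $\Phi_u\equiv df$.
All embeddings are understood to be defined on a slight enlargement of $V$.

\subsection{Thin handles}\label{thin handles}

Let $(X,\lambda)$ be a Liouville cobordism of dimension $2n$.
Let $\Gamma\subset\partial_+X$ be a closed contact submanifold of codimension two with trivialized symplectic normal bundle, and put $\alpha=\lambda|_{T\Gamma}$.
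By the neighborhood theorem for contact submanifolds, the contact form near $\Gamma$ is $g\,(\alpha+\lambda_{\C})$ on $\Gamma\times D^2_\delta$, with $g=1$ along $\Gamma$.
After shrinking $\delta$ and moving $\partial_+X$ slightly along the Liouville flow, we may assume $g\equiv1$.
The Liouville flow then gives coordinates $(s,x,z)$ near $\Gamma$ in which
\begin{equation}\label{collar}
  X=\{s\le0\},\qquad \lambda=e^s\alpha+\lambda_{\C},\qquad Z=\partial_s+\tfrac12r\,\partial_r .
\end{equation}

Now let $(C,\lambda_C)$ be a Liouville cobordism of dimension $2n-2$ with $\partial_-C=\Gamma$ and $\lambda_C|_{T\Gamma}=\alpha$.
Using \eqref{collar}, glue $(C\times D^2_\delta,\lambda_C+\lambda_{\C})$ to $X$ along $\Gamma\times D^2_\delta$.
The positive boundary of the result has the three faces
$$
\partial_+X-(\Gamma\times D^2_\delta),\qquad C\times\partial D^2_\delta,\qquad \partial_+C\times D^2_\delta .
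$$
The Liouville field points outward along each of them, so the corners can be rounded transversely to it.
At the concave corner, for instance, the union is $\{\min(s,r-\delta)\le0\}$, and $Z$ increases both $s$ and $r$.
We obtain a Liouville cobordism.

\begin{defi}\label{thin}
  We call $C\times D^2_\delta$ a \textbf{thin handle}; here $\Gamma$ may be empty.
  A Liouville domain is \textbf{thin} if it is obtained from the empty set by attaching finitely many thin handles and moving the boundary along the Liouville flow.
\end{defi}

\begin{remark}
  Since every component of $C$ meets $\partial_+C$, the cobordism $C$ can be built from handles of index at most $2n-3$.
  Hence $(W,\partial W)$ is $2$-connected for every thin domain $W$, and the hypothesis of Theorem~\ref{classification} is necessary for the existence of a thin structure.
\end{remark}

\subsection{The $h$-principles}\label{h-principles}

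We will use the following published results.
In (H1) and (H2), $C$ is a cobordism each of whose components meets $\partial_+C$.

\begin{itemize}
\item[(H1)] (Gromov \cite[2.4.5]{Gromov}, \cite[Sections 4.4 and 4.5]{EMbook}.)
  If $\dim C<\dim M$, a formal embedding $(f,\Phi_u)$ of $C$ can be deformed through formal embeddings, inside any neighborhood of $f(C)$, so that every $\Phi_u$ has symplectic image.
  This holds for families, relative to a neighborhood of $\partial_-C$ and of a closed set of parameters where the conclusion already holds.

\item[(H2)] (Gromov, see \cite[Section 10.2]{EMbook}.)
  The map $\sigma\mapsto d\sigma$, from the $1$-forms on $C$ with symplectic differential to the non-degenerate $2$-forms, is a weak homotopy equivalence.
  The same holds for forms with a prescribed germ along $\partial_-C$.

\item[(H3)] (Borman, Eliashberg and Murphy \cite{BEM}.)
  Every almost contact structure on a closed manifold is homotopic to an overtwisted contact structure.

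\item[(H4)] (Casals, Pancholi and Presas \cite{CPP}.)
  Let $(\Gamma,\xi_\Gamma)$ and $(Y,\xi)$ be contact manifolds with $\Gamma$ closed and $\dim Y=\dim\Gamma+2\ge5$.
  Call an embedding $\Gamma\to Y$ a formal contact embedding if its differential comes with a homotopy, through injective bundle maps, to a map that pulls $\xi$ back to $\xi_\Gamma$, respecting the coorientations and the conformal symplectic structures.
  Then every formal contact embedding is homotopic through formal contact embeddings to a contact embedding.

\item[(H5)] (Eliashberg and Murphy \cite{EM23}.)
  Let $C$ be a connected cobordism of dimension at least $6$ with $\partial_\pm C\ne\emptyset$.
  Let $\eta$ be a non-degenerate $2$-form compatible with contact structures $\xi_\pm$ on $\partial_\pm C$, where $\xi_-$ is overtwisted.
  Then $\eta$ is homotopic through such forms to $d\lambda_C$, where $(C,\lambda_C)$ is a Liouville cobordism inducing $\xi_\pm$.
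\end{itemize}

\section{Exact embeddings in codimension two}\label{codim two}

The $h$-principle (H1) gives embeddings whose induced form is symplectic, but it does not prescribe that form.
In codimension two there is enough room to correct the form by corrugations.
The case $k=0$ of the next statement is all that is needed for the existence results.

\begin{prop}\label{corrugation}
  Let $(C,\lambda_C)$ be a Liouville cobordism of dimension $2n-2$, and let $(M,d\lambda)$ be an exact symplectic manifold of dimension $2n$.
  Consider a family of formal embeddings $C\to M$ with trivial normal bundle, parametrized by $D^k$, that is exact near
  $$A=(D^k\times\partial_-C)\cup(\partial D^k\times C).$$
  Then the family can be deformed through formal embeddings, relative to $A$ and inside arbitrarily small neighborhoods of the images, into a family of exact embeddings.
\end{prop}

\begin{proof}
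  We suppress the parameter from the notation.
  Near $A$ we have $f^*\lambda=\lambda_C+dF$; extend $F$ arbitrarily to all of $C$.
  By (H1) we may assume that every $\Phi_u$ has symplectic image.
  Composing with symplectic automorphisms of $f^*TM$, we can arrange that this image is always $df(TC)$.
  Up to homotopy, the formal structure is then the same thing as the path of non-degenerate forms $\Phi_u^*d\lambda$, which leads from $d(f^*\lambda)$ to $d\lambda_C$.

  By (H2), this path is homotopic relative to its ends and to $A$ to a path of symplectic forms $d\sigma_u$, where
  $$\sigma_0=f^*\lambda,\qquad \sigma_1=\lambda_C+dF,$$
  and $\sigma_u$ does not depend on $u$ near $A$.
  We will isotope $f$ through symplectic embeddings whose induced forms follow this path up to homotopy.
  Such an isotopy is also a deformation of formal embeddings, so this will prove the proposition.

  Choose an embedding $(x_1,\dots,x_m)\colon C\to\R^m$, and a function $\chi$ that vanishes near $A$ and equals $1$ on the supports of all the forms $\sigma_u-\sigma_0$.
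  Subdivide $[0,1]$ so finely that every increment $\beta=\sigma_{u_{i+1}}-\sigma_{u_i}$ is $C^1$-small.
  Extending $\beta$ by zero on the normal spaces of $C\subset\R^m$, write $\beta=\sum b_l\,dx_l$.
  The functions $b_l$ are $C^1$-small and satisfy $\chi^2b_l=b_l$.
  For a small constant $c>\max|b_l|$ we have
  $$
  \beta=\sum_{l=1}^m\bigl(\chi\sqrt{c+b_l}\,\bigr)^2\,dx_l+\sum_{l=1}^m\bigl(\chi\sqrt c\,\bigr)^2\,d(-x_l).
  $$
  Thus $\beta$ is a sum of $2m$ terms $\rho^2\,d\psi$, where $\rho$ is smooth and vanishes near $A$, and $\rho^2$ is $C^1$-small.
  If the subdivision is fine enough, then adding to $\sigma_{u_i}$ any combination of these terms with coefficients in $[0,1]$ gives a form with symplectic differential.
  It therefore suffices to add one such term at a time.

  So let $f$ be a symplectic embedding with $f^*\lambda=\sigma$, and suppose that $d(\sigma+\tau^2\rho^2d\psi)$ is symplectic for all $\tau\in[0,1]$.
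  By the symplectic neighborhood theorem, $f(C)$ has a neighborhood $C\times D^2_\epsilon$ on which $\lambda=\sigma+\lambda_{\C}+dG$, with $G=0$ on $C\times\{0\}$.
  For large $N$, the maps
  $$
  f_\tau(x)=\Bigl(x,\ \tau\sqrt{2/N}\,\rho(x)\,e^{iN\psi(x)}\Bigr),\qquad \tau\in[0,1],
  $$
  take values in this neighborhood.
  They are embeddings, being graphs, and they agree with $f$ near $A$.
  Moreover
  $$f_\tau^*\lambda=\sigma+\tau^2\rho^2\,d\psi+d(G\circ f_\tau).$$
  Hence $f_1$ induces the required form, up to the differential of a function that vanishes near $A$.
  These exact errors have no effect on the later steps, and at the end we absorb them into $F$.
  The neighborhoods can be chosen continuously in the parameter, and by compactness one $N$ works for all parameters.
\end{proof}

\section{Liouville structures on handlebodies}\label{handlebodies}

The goal of this section is to show that a smooth handle of index at most $2n-3$ can be isotoped to a thin handle.

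\begin{prop}\label{one handle}
  Let $(M,d\lambda)$ be an exact symplectic manifold of dimension $2n\ge8$, and let $X\subset M$ be a domain such that $(X,\lambda)$ is a Liouville cobordism.
  Let $h\subset M$ be a smooth handle of index $j\le2n-3$ attached to $\partial_+X$.
  Then $X\cup h$ is ambiently isotopic to a domain that, with respect to a form $\lambda+dH$, is obtained from $X$ by attaching a thin handle.
  The isotopy and the function $H$ are compactly supported and trivial near $\partial_-X$.
\end{prop}

If $j=0$, we shrink $h$ to a product $D^{2n-2}\times D^2$ in a Darboux chart.
From now on let $j\ge1$, and put $Y=\partial_+X$ and $d=2n-2-j$.
The assumption on $j$ means that $d\ge1$.

Write $h=D^j\times D^{d+2}$, and let $S^d\subset D^{d+1}\times\{0\}\subset D^{d+2}$ be the sphere of radius $\frac12$.
Define
$$
\Gamma=S^{j-1}\times S^d\subset Y,\qquad C=(D^j\times S^d)-B\subset h,
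$$
where $B$ is an open ball in the interior of $D^j\times S^d$.
Then $C$ is a cobordism of dimension $2n-2$ from $\Gamma$ to the sphere $\partial B$, and it is connected because $d\ge1$.
Its normal bundle $\nu$ is trivial; fix an orientation of $\nu$.

Splitting $S^d$ into two hemispheres shows that $C$ is obtained from a collar of $\Gamma$ by attaching a single $j$-handle, with core $D^j\times\{\mathrm{pt}\}$.
Consequently, the union of $X$ with a tubular neighborhood of $C$ is $X$ with one $j$-handle whose core is parallel to that of $h$.
It is therefore ambiently isotopic to $X\cup h$.
This remains true if we move $C$ by an ambient isotopy that preserves $X$.

\subsection{The attaching region}\label{attaching}

We first isotope $\Gamma$ to an overtwisted contact submanifold of $(Y,\xi)$, where $\xi=\ker\lambda|_{TY}$.

Choose a compatible almost complex structure $J$ along $Y$ that preserves $\xi$ and sends $Z$ to the Reeb field, and use the associated metric.
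Let $e_1,e_2$ be a positively oriented orthonormal frame of the normal bundle $\nu|_\Gamma$ of $\Gamma$ in $Y$.
Both $Je_1$ and $e_2$ are sections of the unit sphere bundle of $e_1^\perp\subset TM|_\Gamma$.
The fiber of this bundle is $S^{2n-2}$ and $\dim\Gamma=2n-3$, so the two sections are homotopic.

The evaluation $J\mapsto Je_1$ is a fibration from the orthogonal complex structures to this sphere bundle.
Hence there is a path $J_u$ of orthogonal complex structures on $TM|_\Gamma$ with $J_0=J$ and $J_1e_1=e_2$.
The complex hyperplane fields $\xi_u=TY\cap J_uTY$ form a path of almost contact structures on $TY|_\Gamma$ that starts at $\xi$.
Since $\xi_1$ contains $\nu|_\Gamma$ as a complex line, $\xi_1\cap T\Gamma$ is an almost contact structure on $\Gamma$.
By (H3) it is homotopic to an overtwisted contact structure $\xi_\Gamma$.

The path $\xi_u$ is induced by a path of automorphisms of $TY|_\Gamma$, so the inclusion of $(\Gamma,\xi_\Gamma)$ into $(Y,\xi)$ is a formal contact embedding.
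By (H4) it is isotopic to a contact embedding, for which the symplectic orientation of the normal bundle is the given orientation of $\nu$.
Extend this isotopy to an ambient isotopy of $M$ that preserves $X$, and carry $C$ along.
After a further isotopy, $C$ is tangent to $Z$ near $\Gamma$.
There we have $\lambda|_{TC}=e^s\alpha$, where $\alpha=\lambda|_{T\Gamma}$ is a contact form for $\xi_\Gamma$.

\subsection{The core}\label{core}

Next we isotope $C$, relative to a neighborhood of $\Gamma$, to an exactly embedded Liouville cobordism.

Choose a compatible almost complex structure $J$ on $M$ that preserves $TC$ near $\Gamma$.
Let $e_1,e_2$ now be a positively oriented orthonormal frame of $\nu$ over all of $C$.
By our choice of orientations, $e_2=Je_1$ near $\Gamma$.
The pair $(C,\Gamma)$ has a single cell, of dimension $j<2n-2$.
Hence $e_2$ is homotopic to $Je_1$ relative to a neighborhood of $\Gamma$, through sections of the $S^{2n-2}$-bundle of unit vectors in $e_1^\perp$.
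Taking orthogonal complements, we obtain a homotopy $\Phi_u$ of the inclusion $TC\to TM$ such that $\Phi_1$ has complex image.
The form $\eta=\Phi_1^*d\lambda$ on $C$ is non-degenerate and equals $d(e^s\alpha)$ near $\Gamma$.

By (H3), after a homotopy of $\eta$ near $\partial_+C$ there is a contact structure on $\partial_+C$ compatible with $\eta$.
The cobordism $C$ is connected, its dimension is $2n-2\ge6$, and $\xi_\Gamma$ is overtwisted.
So (H5) gives a Liouville cobordism structure $\lambda_C$ on $C$ that induces $\xi_\Gamma$ on $\Gamma$.

Multiply $\lambda_C$ by a constant so that $\lambda_C|_{T\Gamma}>\alpha$, and attach the part of the symplectization of $\Gamma$ that lies between these two contact forms.
After identifying the collars, we have $\lambda_C=e^s\alpha$ near $\Gamma$.
The germs of $2$-forms along $\Gamma$ that are compatible with $\xi_\Gamma$ form a contractible space, so we may take the homotopy from $\eta$ to $d\lambda_C$ to be constant near $\Gamma$.
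This homotopy is induced by a path of automorphisms of $TC$, which we append to $\Phi_u$.

The inclusion is now a formal embedding of $(C,\lambda_C)$ that is exact near $\Gamma$.
Proposition~\ref{corrugation} gives an isotopy, supported in $M-X$, after which
\begin{equation}\label{exact core}
  \lambda|_{TC}=\lambda_C+dF,\qquad F=0\text{ near }\Gamma .
\end{equation}

\subsection{The handle is convex}\label{convex}

Trivialize the symplectic normal bundle of $C$, and use the restriction of this trivialization to $\Gamma$ to introduce the coordinates \eqref{collar}.
They identify a neighborhood of $\Gamma$ in $C\times D^2_\delta$ with a subset of $M$, in such a way that $\lambda=\lambda_C+\lambda_{\C}$.
If $\delta$ is small enough, the relative symplectic neighborhood theorem extends this identification to a symplectic embedding of $C\times D^2_\delta$ that meets $X$ only in $\Gamma\times D^2_\delta$.

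The form $\lambda-(\lambda_C+\lambda_{\C})$ on $C\times D^2_\delta$ is closed and vanishes near $\Gamma\times D^2_\delta$.
By \eqref{exact core}, it is the differential of a function that vanishes near $\Gamma\times D^2_\delta$.
Extend this function to a compactly supported function $-H$ on $M$ that vanishes near $X$.
Then $\lambda+dH$ equals $\lambda$ on $X$ and $\lambda_C+\lambda_{\C}$ on $C\times D^2_\delta$.

Thus $X\cup(C\times D^2_\delta)$, with its corners rounded as in Section~\ref{thin handles}, is a Liouville cobordism obtained from $X$ by attaching a thin handle.
We have already seen that it is ambiently isotopic to $X\cup h$.
This proves Proposition~\ref{one handle}. \qed

\subsection{Existence of Liouville structures}

\begin{proof}[Proof of Theorem~\ref{ambient}]
  Wall's theorem \cite{Wall} says that if a cobordism of dimension at least $r+4$ is $r$-connected relative to one of its ends, then it can be built on that end without handles of index at most $r$.
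  Take $r=2$ and turn the decomposition upside down.
  This presents $W$ as a union of handles of index at most $2n-3$.
  Starting with $X=\emptyset$, apply Proposition~\ref{one handle} to one handle after the other, each time carrying the remaining handles along by the ambient isotopy.
  The resulting Liouville domain $W'$ is thin.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{hypersurface}]
  Let $\Sigma$ be the hypersurface and $W$ the compact domain that it bounds.
  Write $S^{2n}=W\cup_\Sigma K$.
  By van Kampen's theorem, $\pi_1(W)*\pi_1(K)$ is trivial, so $W$ and $K$ are simply connected.
  By excision,
  $$H_2(W,\Sigma)\cong H_2(S^{2n},K)\cong H_1(K)=0.$$
  The Hurewicz theorem shows that $(W,\Sigma)$ is $2$-connected, and Theorem~\ref{ambient} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{classification}(1) and Theorem~\ref{cobordism}]
  By (H2), the given $2$-form is homotopic to an exact symplectic form $d\lambda$.
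  For a cobordism, the homotopy is relative to $\partial_-W$, and we choose $\lambda$ to be the Liouville form of the symplectization near $\partial_-W$.
  Extend $\lambda$ to an open manifold $M$ obtained by adding collars to $W$.

  Now repeat the proof of Theorem~\ref{ambient}, starting with a collar of $\partial_-W$ as $X$.
  We obtain an isotopy $\phi_t$ of $M$ and a function $H$, both trivial near $\partial_-W$, such that $(W,\phi_1^*(\lambda+dH))$ is a Liouville cobordism.
  It is thin if $\partial_-W=\emptyset$.
  The forms $\phi_t^*d\lambda$ provide the required homotopy.
\end{proof}

\begin{remark}
  Theorem~\ref{ambient} can be applied with $M$ replaced by any neighborhood of $W$.
  This has two consequences.
  First, every closed submanifold of codimension at least three on which the symplectic form is exact can be isotoped so that it has a tubular neighborhood which is a Liouville domain.
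  Second, let $W$ be a domain in an arbitrary symplectic manifold $(M,\omega)$ of dimension at least $8$, with $(W,\partial W)$ $2$-connected.
  Then $H^2(W;\R)\to H^2(\partial W;\R)$ is injective, so $\partial W$ is isotopic to a hypersurface of contact type if and only if $\omega$ is exact on $\partial W$.
\end{remark}

\section{Uniqueness of thin structures}\label{uniqueness}

\subsection{Embeddings of thin domains}

A thin domain satisfies the $h$-principle for embeddings in codimension zero, because its handles reduce the problem to codimension two.

\begin{prop}\label{embeddings}
  Let $(W,\lambda_W)$ be a thin Liouville domain, and let $(M,\lambda)$ be the completion of a Liouville domain of the same dimension.
  Let $f_t\colon W\to M$, $t\in D^k$, be a family of formal embeddings that are exact for $t\in\partial D^k$.
  Then $f_t$ can be deformed, through families of the same kind, into a family of exact embeddings.
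\end{prop}

\begin{proof}
  It suffices to make the family exact near $\Sk(W)$.
  Indeed, the deformation
  $$f\longmapsto Z_M^{T}\circ f\circ Z_W^{-T},\qquad T\ge0,$$
  acts on formal embeddings and preserves exactness, and $Z_W^{-T}(W)$ lies in any given neighborhood of the skeleton when $T$ is large.
  In particular, the statement is not affected by moving $\partial W$ along the Liouville flow.

  We argue by induction on the number of thin handles.
  Write $W=X\cup(C\times D^2_\delta)$ with $X$ thin or empty.
  By induction, the restrictions of the $f_t$ to a neighborhood of $X$ can be deformed into exact embeddings.
  This deformation extends to the formal embeddings of $W$ by the isotopy extension theorem.
  For $t\in\partial D^k$ we use the fact that an isotopy of exact embeddings extends to an ambient Hamiltonian isotopy, so these $f_t$ remain exact.
  We may therefore assume that all $f_t$ are exact near $X$, and that they are exact on $W$ for $t$ near $\partial D^k$.

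  Apply Proposition~\ref{corrugation} to the restrictions of the $f_t$ to $C=C\times\{0\}$.
  The deformation is trivial near $\partial_-C$ and stays close to the images of $C$, so it is supported away from $f_t(X)$.
  Hence it extends to a deformation of the formal embeddings of $W$, relative to a neighborhood of $X$ and to $\partial D^k$.
  Afterwards $f_t|_C$ is exact and $\Phi_u=df_t$ on $TC$.

  In the normal directions, $\Phi_u$ is now a path of trivializations of the normal bundle of $f_t(C)$.
  It leads from the trivialization given by $df_t$ to a symplectic one.
  Using the latter, the symplectic neighborhood theorem extends $f_t|_C$ to symplectic embeddings of a thinner product $C\times D^2_{\delta'}$, which agree with $f_t$ near $X$ and for $t\in\partial D^k$.
  By the uniqueness of tubular neighborhoods, the formal embeddings $f_t$ can be deformed so as to agree with these embeddings near $C$.
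  They are then exact near $X\cup C$, since a neighborhood of this set deformation retracts onto it.

  Finally, a point of the handle that does not lie on $C\times\{0\}$ leaves $W$ under the forward Liouville flow.
  Therefore $\Sk(W)\subset X\cup C$, and the proof is complete.
\end{proof}

\subsection{Thin Liouville manifolds are determined by their formal data}

We now prove Theorem~\ref{classification}(2).
Let $M_0$ and $M_1$ be the completions of $(W,\lambda_0)$ and $(W,\lambda_1)$.
For $R\ge0$, put $W_i^R=Z^R(W)\subset M_i$.
These domains exhaust $M_i$, and they are rescaled copies of $(W,\lambda_i)$, so Proposition~\ref{embeddings} applies to them.

The homotopy from $d\lambda_0$ to $d\lambda_1$ gives a diffeomorphism $\phi\colon M_0\to M_1$ whose differential is homotopic through bundle isomorphisms to a symplectic one.
Thus the restrictions of $\phi$ and of $\phi^{-1}$ to compact domains are formal embeddings.

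By Proposition~\ref{embeddings} with $k=0$, there is an exact embedding $f_1\colon W_0^{1}\to M_1$ that is formally isotopic to $\phi$.
Choose $R_1\ge1$ so that $W_1^{R_1}$ contains the trace of this formal isotopy, and let $g_1\colon W_1^{R_1}\to M_0$ be an exact embedding formally isotopic to $\phi^{-1}$.
Then $g_1\circ f_1$ is formally isotopic to the inclusion $W_0^1\to M_0$.
By Proposition~\ref{embeddings} with $k=1$, it is isotopic to the inclusion through exact embeddings.
After composing $g_1$ with a compactly supported Hamiltonian diffeomorphism, we may therefore assume that $g_1\circ f_1$ is the inclusion.

Exchanging the roles of $M_0$ and $M_1$, we find $R_2\ge2$ and an exact embedding $f_2\colon W_0^{R_2}\to M_1$, formally isotopic to $\phi$, such that $f_2\circ g_1$ is the inclusion.
In particular, $f_2$ extends $f_1$.
Continuing in this way with $R_i\to\infty$, we obtain increasing sequences of exact embeddings $f_i$ and $g_i$.
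Their limits are mutually inverse symplectomorphisms between $M_0$ and $M_1$.
They are exact because they are exact on $W_0^1$ and $W_1^{R_1}$, which are deformation retracts of $M_0$ and $M_1$. \qed

\end{document}
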